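# The balanced state of randomly connected spiking networks with memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study networks of Hawkes-type neurons with memory in which each neuron receives about $K$ frozen random synapses of strength $K^{-1/2}$. Excitation and inhibition are then both of order $\sqrt K$. We prove the balanced-state theory of van Vreeswijk and Sompolinsky for these networks, on any finite time interval on which the balanced solution is stable. The in-degree $K\le N$ may diverge at any speed. Neurons become independent, at an explicit rate. Each is driven by a self-consistent Gaussian process whose mean acts as a Lagrange multiplier for the balance condition. We also identify the law of a neuron given the connectivity. Finally, we show that if $K\gg\log^2N$, one extra spike changes the spike trains of a positive fraction of the network in arbitrarily short time.

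## 1. Introduction

Schmutz [19] derived the mean-field limit of Hawkes processes with age and leaky memory, in order to justify population equations for neurons with adaptation and short-term plasticity. As in [5, 6], his weights are $1/N$, so the limiting input is deterministic.

The standard theory of cortical activity, due to van Vreeswijk and Sompolinsky [23, 24], uses frozen random weights of size $1/\sqrt K$. This scaling has been observed experimentally [2]. The theory predicts that:

1. excitation and inhibition cancel dynamically, and the population activity is a linear function of the external drive;
2. neurons are asynchronous and are driven by Gaussian fluctuations of order one;
3. the frozen connectivity makes the neurons heterogeneous;
4. the dynamics is chaotic, with an infinite Lyapunov exponent.

The derivation neglects correlations between inputs. The tree argument of [8] supports this only under extreme dilution. The extension to dense networks [18] is heuristic.

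**Best previous results.**

- *Weak coupling.* Mean-field limits are known for general weights of bounded total strength [11].
- *Frozen disorder with bounded mean input.* For Gaussian couplings of variance $1/N$ and mean $O(1/N)$, non-Markovian limits were obtained in [3, 4, 10]. For diffusions, universality was proved by Dembo, Lubetzky and Zeitouni [7] and quantified by Arnese and Hu [1]. Touboul [22] treats nonlinear rate networks with sub-Gaussian couplings, with a logarithmic rate.
- *Dynamic balance without frozen disorder.* MacLaurin and Vilanova [14, 15] derive balanced limits for deterministic connectivity. In [14] the network is all-to-all, starts on the stable balanced manifold, and has independent noise at each synapse. Quiñinao and Touboul [17] formulate a general balance conjecture and prove an iterated limit in a one-dimensional model.
- *Hawkes processes with $N^{-1/2}$ weights.* In [9, 16, 20] the weights are centred, so cancellation does not come from feedback.

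**What is new.** We treat frozen disorder and diverging feedback together, for all degrees of sparsity. Theorems 1–3 establish the four predictions in this setting. To my knowledge, this is the first rigorous derivation of the balanced state with frozen random connectivity in a joint limit $N,K\to\infty$.

**Scope.** We assume smooth firing intensities, synapses without delay, and an initial net input of order one. Constants depend on the time horizon. The binary model of [23] is covered at positive temperature, but not with a hard threshold.

**Method.** For fixed weights, Sznitman's coupling [21] has no stability estimate uniform in $N$, as Theorem 3 shows. We therefore average the likelihood row by row, as Ben Arous and Guionnet [3] did for Gaussian couplings (see also [1]). This gives an exact mean-field system in which each intensity is a Bayesian filter for one row of the weight matrix. We control the filter by a multiplicative form of Lindeberg's method; Lindeberg replacement in a likelihood also appears in [7]. We then couple the averaged system to its limit and handle the $\sqrt K$ feedback by a Tikhonov-type argument.

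## 2. Model and results

### 2.1 The network

Fix $T>0$. There are $p$ populations of $N$ neurons each, and $i\in a$ means that neuron $i$ belongs to population $a$.

A *history* $\omega$ consists of an initial datum $\xi$ in a standard Borel space and a finite set of spike times in $(0,T]$. Let $n_t(\omega)$ be the number of spikes strictly before $t$. A measurable function of $(t,\omega)$ is *predictable* if it depends on $\omega$ only through $\xi$ and those spikes.

Population $a$ has a predictable intensity function $f_a(t,\omega,x)$, $x\in\mathbb R$, and a synaptic output
$$Y_a(t,\omega)=Y_a(0,\xi)+\int_0^t\beta_a(s,\omega)\,ds+\sum_{\text{spikes }s\le t}g_a(s,\omega),$$
where $\beta_a$ and $g_a$ are predictable. We often drop the index $a$. We assume, for some $L\ge1$:

- **(A1)** $f$ is $C^3$ in $x$, $0\le f\le L$, and $|\partial_x^kf|\le Lf$ for $k=1,2,3$.
- **(A2)** $|Y(0,\xi)|\le L$, $|g|\le L$, and $|\beta|\le L(1+n_t)$.
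- **(A3)** If $\omega$ has no spike in $[s,t)$, then each of $f(\cdot,\omega,x)$, $g(\cdot,\omega)$, $\beta(\cdot,\omega)$ changes by at most $L(1+n_t)(t-s)$ between $s$ and $t$.

The initial data are independent, with a fixed law for each population. Write $Y_j(t)=Y(t,\omega_j)$. Neuron $i\in a$ spikes with intensity $f_a(t,\omega_i,X_i(t))$, where
$$X_i(t)=\sqrt K\,I_a(t)+\sum_jW_{ij}Y_j(t-).$$
The drive $I:[0,T]\to\mathbb R^p$ has a Lipschitz derivative, and $1\le K\le N$. The weights satisfy:

- **(W)** The $W_{ij}$, including the diagonal ones, are independent of each other and of the initial data. For $i\in a$ and $j\in b$, their law depends only on $(a,b,N)$, and
$$|W_{ij}|\le \frac L{\sqrt K},\qquad \mathbb EW_{ij}=\frac{\sqrt K}{N}J_{ab},\qquad \operatorname{Var}W_{ij}=\frac{S^N_{ab}}N .$$
The matrix $J$ is invertible, and $S^N\to S$.

The main example is $W_{ij}=J_{ab}K^{-1/2}\,\mathrm{Bernoulli}(K/N)$ with $K/N$ convergent. Then $S^N_{ab}=J_{ab}^2(1-K/N)$.

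The neurons of [19] correspond to
$$f=f(A_{t-},\mathbf M_{t-},x),\qquad Y(t)=H_t+\sum_{s\le t}h(t-s,A_{s-},\mathbf M_{s-}).$$
They are covered under Assumption 1 of [19] and (A1), provided $\mathbf M_0$ is bounded and $H,h$ are uniformly bounded together with two time derivatives. Condition (A1) allows a logistic function $\sigma$ with a history-dependent shift, multiplied by a refractory factor that may vanish. Binary Glauber neurons correspond to $Y\in\{0,1\}$, $\beta=0$, $g=1-2Y(t-)$, and $f$ proportional to $\sigma(g\cdot(x-\theta)/\text{temperature})$.

Put $V_{ij}=W_{ij}-\mathbb EW_{ij}$ and $\bar Y_a=N^{-1}\sum_{j\in a}Y_j$. Then
$$X_i(t)=U_a(t-)+\sum_jV_{ij}Y_j(t-),\qquad U=\sqrt K\,(I+J\bar Y).\tag{1}$$
A priori, the mean input $U$ is of order $\sqrt K$.

### 2.2 The limit

Let $u\in C([0,T],\mathbb R^p)$, and let $Q=(Q_a)$ be Lipschitz covariance kernels. For each $a$, consider one neuron with input $u_a+G_a$. Here $G_a$ is a continuous centred Gaussian process with covariance $Q_a$, independent of $\xi$ and of the spiking noise. Let $\mu_a$ be the law of its history, and let $y_a(t)=\mathbb EY_a(t)$.

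We call $(u,Q)$ a **balanced solution** if
$$Q_a(t,s)=\sum_bS_{ab}\,\mathbb E[Y_b(t)Y_b(s)],\qquad I(t)+Jy(t)=0.\tag{2}$$
The second equation determines $u$ implicitly. Define
$$R_a(t,v_a)=\mathbb E\big[\beta_a(t,\omega)+g_a(t,\omega)f_a(t,\omega,v_a+G_a(t))\big],$$
$$F(t,v)=\dot I(t)+JR(t,v),\qquad D(t)=\operatorname{diag}\big(\partial_vR_a(t,u_a(t))\big).$$
Since $\dot y(t)=R(t,u(t))$, the balance condition is equivalent to $I(0)+Jy(0)=0$ together with $F(t,u(t))=0$ for all $t$.

The solution is **stable** if, for every $t$, all eigenvalues of $JD(t)$ have negative real part. Note that $R(0,\cdot)$ is determined by the initial laws and $S$.

**Proposition 1.** *Suppose $I(0)+Jy(0)=0$, $F(0,v_0)=0$, and $\partial_vR(0,v_0)$ is invertible. There is a unique maximal balanced solution with $u(0)=v_0$ and $D(t)$ invertible. Either it is defined on $[0,T]$, or $|D(t)^{-1}|\to\infty$ at the end of its interval of existence. On compact intervals, $u$ is Lipschitz and $D$ is continuous.*

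### 2.3 Main results

Fix a stable balanced solution on $[0,T]$. Fix a compact subset $\mathcal K$ of the basin of attraction of $u(0)$ for the equation $\dot v=F(0,v)$. Put
$$\varepsilon=K^{-1/2}+K^{1/4}N^{-1/2}+|S^N-S|+\mathbb P(U(0)\notin\mathcal K).$$
The last term vanishes if the initial outputs are deterministic and $0\in\mathcal K$. It is $O(K/N)$ whenever $0$ is interior to $\mathcal K$. The other terms tend to zero whenever $K\to\infty$.

Probabilities include the randomness of $W$ unless we condition on it. Constants $C,c>0$ never depend on $N$ or $K$.

**Theorem 1 (balance and propagation of chaos).**

*(a) The histories $\omega_i$ can be coupled with mutually independent histories $\bar\omega_i$, of law $\mu_a$ for $i\in a$, so that*
$$\mathbb P(\omega_i\ne\bar\omega_i)\le C\varepsilon\quad\text{for every }i.$$

*(b) We have $\mathbb P(\sup_{t\le T}|U(t)|>C)\le C\varepsilon$, and for every $t\le T$,*
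$$\mathbb E\big[|U(t)-u(t)|\wedge1\big]\le C\big(\varepsilon+e^{-c\sqrt K\,t}\big).$$

By (a), any $k$ neurons are within $Ck\varepsilon$ of the product law in total variation. Also, for measurable $|\varphi|\le1$,
$$\mathbb E\Big|\frac1N\sum_{i\in a}\varphi(\omega_i)-\mu_a(\varphi)\Big|\le C\varepsilon .$$
By Markov's inequality, this law of large numbers holds conditionally on a typical $W$.

If $\varepsilon\to0$, part (b) gives, for $t>0$,
$$\bar Y(t)=-J^{-1}I(t)+K^{-1/2}J^{-1}u(t)+o_{\mathbb P}(K^{-1/2}).$$
Thus the population response is linear to leading order, whatever the neuronal nonlinearity. When $K\asymp N$, its fluctuations are $o(N^{-1/2})$, which is smaller than for independent neurons. This is a form of the active decorrelation predicted in [18].

For kernels, write $q\preceq Q$ if $Q-q$ is positive semidefinite. If $0\preceq q_a\preceq Q_a$, we can split $G_a=\zeta_a+\tilde G_a$ into independent centred Gaussian processes with covariances $q_a$ and $Q_a-q_a$.

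**Theorem 2 (fixed connectivity).** *There is a unique continuous $q$ with $0\preceq q_a\preceq Q_a$ and*
$$q_a(t,s)=\sum_bS_{ab}\,\mathbb E\big[\,\mathbb E(Y_b(t)\mid\zeta_b)\;\mathbb E(Y_b(s)\mid\zeta_b)\big].\tag{3}$$
*Let $\varphi,\psi$ be measurable and bounded by $1$.*

*(a) If $\varepsilon\to0$, the empirical distribution of $(\mathbb E[\varphi(\omega_i)\mid W])_{i\in a}$ converges weakly, in probability, to the law of $\mathbb E[\varphi(\omega)\mid\zeta_a]$.*

*(b) For $i\neq j$, we have $\mathbb E\big[\operatorname{Cov}(\varphi(\omega_i),\psi(\omega_j)\mid W)^2\big]\le C\varepsilon$.*

Each neuron therefore carries its own frozen field $\zeta_a$. By Jensen's inequality, the variance of $\zeta_a(t)$ is at least $\sum_bS_{ab}y_b(t)^2$.

For the last theorem, construct the network from independent unit Poisson measures $\pi_i$ on $[0,T]\times[0,L]$. Neuron $i$ spikes at an atom $(t,z)$ of $\pi_i$ if $z\le f(t,\omega_i,X_i(t))$. Assume that some population $a$ satisfies:

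- **(N)** $S_{aa}>0$ and $|g_a|\ge\gamma>0$. For every $B$, $|\partial_xf_a(t,\omega,x)|$ is bounded away from zero on $\{|x|\le B,\ n_t(\omega)=0\}$.

Fix $t_0\in(0,T)$. Run a second copy with the same weights, initial data and Poisson measures. In it, force $n_0$ prescribed neurons of population $a$ to emit one extra spike at time $t_0$.

**Theorem 3 (chaos).** *Assume (N), $\varepsilon\to0$, $1\le n_0=o(N)$, and $\log(N/n_0)=o(\sqrt K)$. There are $c,s_0>0$ such that, for each $s\in(0,s_0]$, with probability tending to one at least $cs^2N$ neurons have different spike trains on $[t_0,t_0+s]$ in the two copies.*

If $K\gg\log^2N$, one may take $n_0=1$. For every $K\to\infty$, some vanishing fraction $n_0/N$ suffices.

### 2.4 An example that is stable for all time

Take
$$f_a=\sigma\Big(x-\theta_a+\sum_{s<t}\mathfrak h_a(t-s)\Big),\qquad Y(t)=\sum_{s\le t}e^{-(t-s)}.$$
The sums run over the neuron's own spikes. The memory kernels $\mathfrak h_a$ are Lipschitz and decay exponentially, with arbitrary amplitude.

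Start from rest and switch on a Lipschitz stimulus $\iota$, so that $I(0)=0$ and $\dot I+I=\iota$. Suppose the components of $r(t)=-J^{-1}\iota(t)$ stay in a compact subset of $(0,1)$.

The balance condition reads $\mathbb E\sigma(u_a(t)+Z_a(t))=r_a(t)$, where $Z_a=G_a-\theta_a+\sum\mathfrak h_a$. The spikes are a subset of a rate-one Poisson process, so $\mathbb EZ_a(t)^2$ is bounded uniformly in $t$. By Chebyshev's inequality, $u$ is uniformly bounded. Hence
$$0<d_0\le D_{aa}(t)=\mathbb E\sigma'(u_a(t)+Z_a(t))\le\tfrac14 .$$
Here $d_0$ depends only on $\theta$, $\mathfrak h$, the range of $r$, and an upper bound on $S$. By Proposition 1, the balanced solution exists for all time.

- For one inhibitory population ($J<0$), it is always stable and the basin is $\mathbb R$.
- For an excitatory and an inhibitory population, it is stable for all time if $\det J>0$ and $J_{EE}<4d_0|J_{II}|$. The basin contains $0$ when each $r_a(0)$ is close to $\sigma(-\theta_a)$.

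In these cases all three theorems apply for every $T$, with Bernoulli weights, $K\to\infty$ and $\lim K/N<1$.

## 3. Comparing likelihoods

Theorem 2 requires several trials on the same network. We therefore work throughout with a fixed number $m$ of trials; Theorem 1 is the case $m=1$. A neuron now has histories $\omega=(\omega^1,\dots,\omega^m)$ with independent initial data.

Fix $t$. An *input* is a bounded measurable function $x$ on $([0,t)\times\{1,\dots,m\})\cup\{*\}$. The extra index $*$ carries the current input and is assigned the time $t$. Define
$$\mathcal L_t(\omega,x)=\prod_{r=1}^m\Big[\prod_{s\in\omega^r,\,s<t}f(s,\omega^r,x(s,r))\Big]\exp\Big(-\int_0^tf(s,\omega^r,x(s,r))\,ds\Big),$$
$$\mathcal L^r_t(\omega,x)=f(t,\omega^r,x(*))\,\mathcal L_t(\omega,x).$$

We use the likelihood formula for point processes [12]. A finite family of point processes with no common jumps and bounded predictable intensities $\lambda^k$ has density
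$$\prod_k\Big[\prod_{\text{spikes $s$ of }k}\lambda^k(s)\Big]e^{-\int\lambda^k(s)\,ds}.$$
The reference measure $d\omega$ is the law of the initial data times Lebesgue measure on ordered spike times, summed over the numbers of spikes. In particular, $\mathcal L_t(\cdot,x)$ is the density of the history before $t$ of a neuron with input $x$.

Fix $\omega$ with $n$ spikes in total before $t$. Let $\Psi$ be $\mathcal L_t(\omega,\cdot)$ or $\mathcal L_t^r(\omega,\cdot)$. By (A1), each factor vanishes either for all $x$ or for none. So either $\Psi\equiv0$, or
$$\Psi(x)=\exp\int\phi(\tau,x(\tau))\,\rho(d\tau).\tag{4}$$
Here $\rho$ is Lebesgue measure plus unit masses at the spikes, plus a unit mass at $*$ in the case of $\mathcal L^r_t$. The function $\phi$ equals $\log f$ at the atoms and $-f$ elsewhere. Its first three $x$-derivatives are bounded by $C$, and $\rho$ has mass at most $C(1+n)$.

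For two Gaussian inputs $x^0,x^1$ with bounded means and covariances, let $\mathsf m$ be the difference of their means and $\mathsf Q$ the difference of their covariances. Set
$$\alpha(\tau)=|\mathsf m(\tau)|+\sup\{|\mathsf Q(\tau',\tau'')|:\tau',\tau''\text{ not later than }\tau\}.$$
For $\theta\in[0,1]$, let $x^\theta$ be Gaussian with linearly interpolated mean and covariance.

**Lemma 1.** *We have*
$$\Big|\frac d{d\theta}\mathbb E\Psi(x^\theta)\Big|\le C(1+n)\,\mathbb E\Psi(x^\theta)\int\alpha\,d\rho.\tag{5}$$
*Let $\mathbb E^\theta$ refer to a neuron with input $x^\theta$. If $\Phi$ depends on the history before $t$ and $|\Phi|\le(1+n)^2$, then*
$$|(\mathbb E^1-\mathbb E^0)\Phi|\le C\sum_r\int_0^t\alpha(s,r)\,ds,\tag{6}$$
$$\big|(\mathbb E^1-\mathbb E^0)[\Phi\, f(t,\omega^r,x(*))]\big|\le C\alpha(*)+C\sum_{r'}\int_0^t\alpha(s,r')\,ds.\tag{7}$$

*Proof.* Realize the centred part of $x^\theta$ as $\sqrt\theta\,G^1+\sqrt{1-\theta}\,G^0$, with $G^0,G^1$ independent. The function $\Psi$ and its derivatives are bounded. Gaussian integration by parts in (4) shows that the derivative in (5) equals
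$$\mathbb E\Big[\Psi\Big(\int\phi'\,\mathsf m\,d\rho+\frac12\int\phi''\,\mathsf Q(\tau,\tau)\,d\rho+\frac12\iint\phi'(\tau)\phi'(\tau')\,\mathsf Q(\tau,\tau')\,d\rho\,d\rho\Big)\Big].$$
Since $|\mathsf Q(\tau,\tau')|\le\alpha(\tau)+\alpha(\tau')$, this gives (5).

Multiply (5) by $|\Phi|$ and integrate in $d\omega\,d\theta$. The measure $\mathbb E\mathcal L_t(\omega,x^\theta)\,d\omega$ is the law of a neuron whose spikes in each trial are a subset of a rate-$L$ Poisson process. Mecke's formula for these Poisson processes gives
$$\mathbb E^\theta\Big[(1+n)^3\sum_{\text{spikes }\tau}\alpha(\tau)\Big]\le C\sum_r\int_0^t\alpha(s,r)\,ds .$$
Together with $\mathcal L^r_t\le L\mathcal L_t$, this proves (6) and (7). ∎

The next estimate is a *relative* one. This is what allows us to take ratios of likelihoods.

**Lemma 2.** *Let $z_1,\dots,z_{pN}$ be deterministic inputs with $\|z_j\|_\infty\le C(1+n_j)$, where $n_j\ge0$ and $N^{-1}\sum_je^{n_j}\le A$. Let $(V_j)$ be a row of $V$, and let $\Gamma_j$ be independent centred Gaussians with the same variances. Suppose $\Psi\not\equiv0$, $(1+n)^3\le\sqrt K$, and $K$ exceeds a suitable constant. Then, for every deterministic input $x$,*
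$$\Big|\log\frac{\mathbb E\Psi(x+\sum_jV_jz_j)}{\mathbb E\Psi(x+\sum_j\Gamma_jz_j)}\Big|\le\frac{C_A(1+n)^3}{\sqrt K}.$$

*Proof.* Put $\kappa_j=C(1+n)(1+n_j)$. By (4), for any input $x'$,
$$|\partial_v^k\Psi(x'+vz_j)|\le\kappa_j^k\,\Psi(x'+vz_j)\quad(k\le3),\qquad e^{-\kappa_j|v|}\le\frac{\Psi(x'+vz_j)}{\Psi(x')}\le e^{\kappa_j|v|}.$$
We have $1+n\le K^{1/6}\le N^{1/6}$ and $n_j\le\log(AN)$. Hence $\kappa_j\le C\sqrt N$, and $\kappa_j|V_j|\le(1+n_j)/2$ for large $K$. Since $\mathbb E|V_j|^3\le C/(N\sqrt K)$ and $K\le N$,
$$\mathbb E\big[|V_j|^3e^{\kappa_j|V_j|}\big]+\mathbb E\big[|\Gamma_j|^3e^{\kappa_j|\Gamma_j|}\big]\le\frac{Ce^{n_j/2}}{N\sqrt K}.$$

Replace the $V_j$ by the $\Gamma_j$ one at a time. At step $j$, let $x'$ be the sum of all the other terms, including $x$. The first two moments of $V_j$ and $\Gamma_j$ agree, so Taylor's formula gives
$$|\mathbb E\Psi(x'+V_jz_j)-\mathbb E\Psi(x'+\Gamma_jz_j)|\le\frac{C\kappa_j^3e^{n_j/2}}{N\sqrt K}\,\mathbb E\Psi(x').$$
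By Jensen's inequality, both expectations on the left are at least $e^{-C\kappa_j/\sqrt N}\,\mathbb E\Psi(x')\ge c\,\mathbb E\Psi(x')$. Their logarithms therefore differ by at most $C(1+n)^3e^{n_j}/(N\sqrt K)$. Sum over $j$. ∎

## 4. The limit equations

**Proof of Proposition 1.** Let $\mathcal S(u,Q)$ be the right side of the first equation in (2). Write $\|Q\|_t$ for the supremum norm on $[0,t]^2$.

By (A2) and Poisson domination, $\mathcal S(u,Q)$ is bounded by $C_0$ and is $C_0$-Lipschitz, with $C_0$ independent of the input. Let $\mathcal Q$ be the set of families of covariance kernels with these two properties. It is closed under uniform convergence. For $Q,Q'\in\mathcal Q$, (6) and (7) give
$$\|\mathcal S(u,Q)-\mathcal S(u',Q')\|_t\le C\int_0^t\big(|u-u'|(s)+\|Q-Q'\|_s\big)\,ds,\tag{8}$$
$$|R^{u,Q}(t,v)-R^{u',Q'}(t,v)|\le C\int_0^t|u-u'|(s)\,ds+C\|Q-Q'\|_t.\tag{9}$$

Uniformly in $u$ and $Q\in\mathcal Q$, the functions $R$, $\partial_vR$ and $\partial_v^2R$ are bounded, and
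$$|R(t,v)-R(s,v)|\le C|t-s|,\qquad|\partial_vR(t,v)-\partial_vR(s,v)|\le C|t-s|^{1/2}.\tag{10}$$
To prove the first bound, let $s<t$. Replacing the time argument $t$ of $\beta,g,f$ by $s$ costs $C(t-s)$, by (A3) and Poisson domination. Then apply (7) at time $s$ to two inputs with the same past, one with $x(*)=v+G(t)$ and the other with $x(*)=v+G(s)$. Here $\alpha(*)\le C(t-s)$, and $\alpha=0$ elsewhere. The second bound follows from the first and Landau's inequality $\|\varphi'\|_\infty^2\le4\|\varphi\|_\infty\|\varphi''\|_\infty$.

Suppose a solution is given on $[0,t_0]$, possibly with $t_0=0$, and $D_0=D(t_0)$ is invertible. Consider its extensions $(u,Q)$ to $[0,t_0+h]$ such that $Q\in\mathcal Q$, $u$ is continuous, and $|u(t)-u(t_0)|\le\varrho$ for $t\ge t_0$. They form a nonempty complete metric space under the sum of the supremum distances. Map $(u,Q)$ to
$$\tilde Q=\mathcal S(u,Q),\qquad\tilde u(t)=u(t)-D_0^{-1}\big[R^{u,\tilde Q}(t,u(t))+J^{-1}\dot I(t)\big].$$
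By causality, this changes nothing on $[0,t_0]$.

By (10), we can choose $\varrho$ and then $h$, depending only on a bound for $|D_0^{-1}|$, with the following property. For $t\in[t_0,t_0+h]$, the map
$$v\mapsto v-D_0^{-1}[R^{u,\tilde Q}(t,v)+J^{-1}\dot I(t)]$$
is $\frac12$-Lipschitz on the ball of radius $\varrho$ about $u(t_0)$, and it moves the centre by at most $\varrho/2$.

The space of extensions is therefore invariant. By (8) and (9), our map has Lipschitz constant at most $\frac12+C(1+|D_0^{-1}|)h$, which is less than $1$ for small $h$. Its fixed point extends the solution, and $D$ remains invertible on the extension. The fixed-point equation and (10) give
$$|u(t)-u(s)|\le\tfrac12|u(t)-u(s)|+C|D_0^{-1}||t-s|,$$
so $u$ is Lipschitz. Continuity of $D$ follows from (10).

Any other continuous solution extending the given one lies in our space for small $h$, which gives uniqueness. Iterating the construction gives the stated alternative. ∎

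**Existence and uniqueness in (3).** The continuous kernels with $0\preceq q\preceq Q$ form a nonempty closed set. The right side of (3) preserves this set, because its difference from $Q_a$ is
$$\sum_bS_{ab}\,\mathbb E\operatorname{Cov}(Y_b(t),Y_b(s)\mid\zeta_b).$$
The right side of (3) also equals $\sum_bS_{ab}\,\mathbb E[Y_b(t,\omega^1)Y_b(s,\omega^2)]$ for two trials with inputs $u+\zeta+\tilde G^r$, where the $\tilde G^r$ are independent copies of $\tilde G$. By (6), the images of $q$ and $q'$ differ in $\|\cdot\|_t$ by at most $C\int_0^t\|q-q'\|_s\,ds$. Picard iteration gives a unique fixed point. ∎

With this $q$, put $G_a(t,r)=\zeta_a(t)+\tilde G_a^r(t)$ for $r\le m$. Let $\mu_a^{(m)}$ be the law of $m$ trials with input $u_a+G_a$. Each trial has law $\mu_a$. By (2) and (3),
$$\mathbb E[G_a(t,r)G_a(s,r')]=\sum_bS_{ab}\,\mu_b^{(m)}\big[Y(t,\omega^r)Y(s,\omega^{r'})\big].\tag{11}$$

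## 5. Proof of Theorem 1

Run $m$ trials of the network that are independent given $W$, with mean inputs $U^r$. We prove Theorem 1 with $\mu_a$ replaced by $\mu_a^{(m)}$. We may assume that $K$ is large, since otherwise $\varepsilon\ge c$.

### Step 1. Averaging out the weights

For a law $\nu$ on inputs, set
$$\Lambda_t^r(\omega,\nu)=\frac{\int\mathcal L_t^r(\omega,x)\,\nu(dx)}{\int\mathcal L_t(\omega,x)\,\nu(dx)}\in[0,L],$$
with the convention $0/0=0$.

Freeze all the histories. Let $\nu^r_{a,t}$ be the law of the input
$$x(s,r')=U_a^{r'}(s-)+\sum_jV_j\,Y(s-,\omega_j^{r'}),\qquad x(*)=x(t,r),$$
where $(V_j)$ is a fresh row of $V$ for population $a$. For $i\in a$, define the predictable function
$$\lambda_i^r(t)=\Lambda^r_t(\omega_i,\nu^r_{a,t}).$$

*After averaging over $W$, the network is the point process with intensities $\lambda_i^r$.* Indeed, its density given $W$ is $\prod_i\mathcal L_T(\omega_i,X_i)$. For fixed histories, the $i$-th factor depends only on row $i$ of $W$. The averaged density is therefore $\prod_iB_i(T)$, where $B_i(t)$ is the denominator of $\lambda^r_i(t)$.

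Now $B_i(0)=1$. Between spikes of $i$ we have $\dot B_i=-B_i\sum_r\lambda_i^r$. At a spike of $i$ in trial $r$, $B_i$ is multiplied by $\lambda_i^r$. So $\prod_iB_i(T)$ is exactly the likelihood associated with the intensities $\lambda_i^r$.

Similarly, let $\bar\lambda_a^r(t,\omega;v)$ be $\Lambda_t^r$ evaluated at the Gaussian input with past $u_a+G_a$ and current value $x(*)=v+G_a(t,r)$. By the same argument, $\mu_a^{(m)}$ has intensities $\bar\lambda_a^r(t,\omega;u_a(t))$. The denominator of $\bar\lambda^r_a$ is the density of the history before $t$. Hence, using (A1) for the second bound,
$$\mu_a^{(m)}\big[\beta(t,\omega^r)+g(t,\omega^r)\bar\lambda_a^r(t,\omega;v)\big]=R_a(t,v),\qquad|\partial_v\bar\lambda_a^r|\le L^2.\tag{12}$$

### Step 2. The coupling and its error terms

Take independent unit Poisson measures $\pi_i^r$ on $[0,T]\times[0,L]$. Construct $\omega_i$ by thinning them with $\lambda_i^r(t)$. Construct $\bar\omega_i$, from the same initial data, by thinning them with $\bar\lambda_a^r(t,\bar\omega_i;u_a(t))$. The $\omega_i$ have the law of the network. The $\bar\omega_i$ are independent, with laws $\mu_a^{(m)}$.

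Let $T_i$ be the first time at which $\omega_i$ and $\bar\omega_i$ differ. Let $P_i(t)$ count the atoms of $\pi_i^1,\dots,\pi_i^m$ up to time $t$, and put $w_i=e^{P_i}$. Define
$$\Delta(t)=\max_r|U^r(t)-u(t)|,\qquad H_i(t)=\int_0^t(\Delta(s-)\wedge1)\,dP_i(s),$$
$$\delta(t)=\frac1N\sum_i\Big[w_i(t)\mathbf 1_{T_i\le t}+w_i(t)^2H_i(t)\Big].$$

Let $\mathcal A$ be the event that $N^{-1}\sum_iw_i(T)^2\le A:=2p\,\mathbb Ew_1(T)^2$ and that $U^r(0)\in\mathcal K$ for all $r$. By Chebyshev's inequality, $\mathbb P(\mathcal A^c)\le C\varepsilon$.

We need three error terms.

**(i)** Let $\eta_1$ be the supremum over $b,t,s,r,r'$ of the absolute deviation of
$$\frac1N\sum_{j\in b}Y(t,\bar\omega_j^r)Y(s,\bar\omega_j^{r'})$$
from its mean. Split $Y=Y^+-Y^-$ using the positive and negative parts of $Y(0)$, $\beta$ and $g$. The four resulting products are nondecreasing in both times, have moments of all orders, and have Lipschitz means. It therefore suffices to bound their deviations on a grid of mesh $T/N$, at a cost $C/N$. At each of the $O(N^2)$ grid points, the deviation has $L^{12}$ norm at most $CN^{-1/2}$. Thus
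$$\mathbb E\eta_1\le CN^{-1/3}\le C(K^{-1/2}+K^{1/4}N^{-1/2}).$$

**(ii)** For a constant $B$ fixed in Step 4, put
$$\chi(t)=\max_{a,r}\sup_{|v|\le B}\Big|\frac1N\sum_{i\in a}\big[\beta(t,\bar\omega_i^r)+g(t,\bar\omega_i^r)\bar\lambda_a^r(t,\bar\omega_i;v)\big]-R_a(t,v)\Big|.$$
By (12), the expression inside the absolute value and its $v$-derivative are centred averages of independent variables with bounded variance. The Sobolev inequality on $[-B,B]$ gives $\mathbb E\chi(t)^2\le C/N$. Put $\eta_2=K^{1/4}\|\chi\|_{L^2(0,T)}$.

**(iii)** Let $\eta_3$ be the supremum over $[0,T]$ of the absolute difference between $\delta$ and its compensator. An atom belonging to neuron $i$ makes $\delta$ jump by at most $w_i(T)^2(1+P_i(T))/N$. By Doob's inequality, $\mathbb E\eta_3^2\le C/N$.

Altogether,
$$\eta:=K^{-1/2}+|S^N-S|+\eta_1+\eta_2+\eta_3\quad\text{satisfies}\quad\mathbb E\eta\le C\varepsilon.$$

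### Step 3. The slow variables

We claim that on $\mathcal A$, for almost every $t$ and all $i\in a$,
$$|\lambda_i^r(t)-\bar\lambda_a^r(t,\omega_i;U_a^r(t))|\le Cw_i(t)\Big[\eta+\delta(t)+\int_0^t\Delta+H_i(t)\Big].\tag{13}$$

The left side is at most $L$. So the claim is trivial if $(1+P_i(t))^3>\sqrt K$, or if $\Delta(s-)>1$ at an earlier atom of neuron $i$. It is also trivial if $\mathcal L_t^r(\omega_i,\cdot)\equiv0$.

In the remaining case, apply Lemma 2, with $n_j=P_j(T)$, to the numerator and denominator of $\lambda_i^r$. This replaces $\nu_{a,t}^r$ by the Gaussian law with the same mean and covariance. That covariance is
$$\sum_bS^N_{ab}\,\frac1N\sum_{j\in b}Y(s-,\omega_j^{r'})Y(s'-,\omega_j^{r''}).$$
For $s,s'\le t$, it differs from (11) by at most $C(\eta+\delta(t))$. The mean differs from that of the input defining $\bar\lambda_a^r(t,\omega_i;U_a^r(t))$ by at most $\Delta(s-)$ at times $s<t$, and the two means agree at $*$.

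Now integrate (5) in logarithmic form, again for numerator and denominator. The logarithms of the two intensities in (13) differ by at most $C(1+P_i(t))^3$ times the bracket in (13). Since both intensities are at most $L$, the claim follows.

We next bound the compensator of $\delta$. Atoms of neuron $i$ arrive at rate $mL$. Each multiplies $w_i$ by $e$ and adds $\Delta\wedge1$ to $H_i$. Before $T_i$, the two histories separate at rate
$$\sum_r|\lambda_i^r(t)-\bar\lambda_a^r(t,\omega_i;u_a(t))|.$$
By (12) and (13), on $\mathcal A$ the compensator of $\delta$ therefore has density at most
$$C\delta+\frac CN\sum_iw_i^2\Big[\Delta+\eta+\delta+\int_0^t\Delta+H_i\Big]\le C\Big[\delta+\Delta+\eta+\int_0^t\Delta\Big].$$
Gronwall's lemma, applied pathwise, yields
$$\delta(t)\le C\Big(\eta+\int_0^t\Delta\Big)\quad\text{on }\mathcal A.\tag{14}$$

### Step 4. The fast variable

By (1),
$$dU^r=\sqrt K\,\big[F(t,U^r)+\mathrm{err}^r(t)\big]dt+dM^r,\tag{15}$$
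where $M^r$ is a martingale with jumps at most $C\sqrt K/N$, and the bracket equals
$$\dot I+J\Big(\frac1N\sum_{i\in a}\big[\beta(t,\omega_i^r)+g(t,\omega_i^r)\lambda_i^r(t)\big]\Big)_{a}.$$
On $\mathcal A$, this bracket is bounded by a constant $C_1$ that does not depend on $B$.

In this expression, first replace $\lambda_i^r$ using (13), and then replace $\omega_i$ by $\bar\omega_i$. The second replacement costs $C\delta$. By (14), on $\mathcal A$,
$$|\mathrm{err}^r(t)|\le C\Big(\chi(t)+\eta+\int_0^t\Delta\Big)\quad\text{whenever }|U^r(t)|\le B.\tag{16}$$

Let $\Phi^t_\theta$ be the flow of $dv/d\theta=F(t,v)$ with $t$ frozen. The matrices $JD(t)$ form a compact set of stable matrices, and $\partial_v^2F$ is bounded. So $u(t)$ is locally exponentially stable, uniformly in $t$. Also, compact subsets of the basin of $u(0)$ are attracted uniformly. Hence there are $\varrho\in(0,1]$ and $\Theta\ge1$ such that
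$$\begin{aligned}|\Phi_\Theta^t(v)-u(t)|&\le\tfrac12|v-u(t)|&&\text{if }|v-u(t)|\le\varrho,\\ |\Phi^0_\Theta(v)-u(0)|&\le\varrho/2&&\text{if }v\in\mathcal K.\end{aligned}\tag{17}$$
Fix $B=\max_{\mathcal K}|v|+\sup|u|+C_1\Theta+2$.

Cut $[0,T]$ into blocks $[t_k,t_{k+1}]$, $k\ge0$, of length $h=\Theta/\sqrt K$. The last block may be shorter. Put
$$z_k=\max_r\sup_{t\in[t_k,t_{k+1}]}|M^r(t)-M^r(t_k)|,\qquad\bar z=h\sum_kz_k.$$
The number of jumps in a block is dominated by a Poisson variable of mean $CNh$, and $Nh\ge1$. The Burkholder–Davis–Gundy inequality gives
$$\mathbb Ez_k^4\le C(K/N^2)^2(Nh)^2\le CK/N^2 .$$
So $\mathbb Ez_k\le C\varepsilon$ and $\mathbb E\bar z\le C\varepsilon$. There are $O(\sqrt K)$ blocks, and $K^{3/2}/N^2\le\varepsilon$. Thus, for any fixed $c_0\in(0,1]$, the event
$$\mathcal G=\mathcal A\cap\{\eta+\max_kz_k\le c_0\}$$
satisfies $\mathbb P(\mathcal G^c)\le C\varepsilon$.

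Work on $\mathcal G$. Put $\Delta_k=\Delta(t_k)$ for $k\ge1$, and set $\Delta_0=\varrho$ by convention. Put
$$a_k=\int_0^{t_k}\Delta,\qquad b_k=\eta+a_k+z_k .$$
We show by induction that $\Delta_k\le\varrho$ at the start of every block, if $c_0$ is small.

Suppose this holds up to index $k$. Then $|U^r|\le B$ on $[0,t_{k+1}]$, by the choice of $B$. For $l\le k$ we have $a_{l+1}\le a_l+Ch$, and also $h\le\Theta\eta$. By (16) and the Cauchy–Schwarz inequality,
$$\sqrt K\int_{t_l}^{t_{l+1}}|\mathrm{err}^r|\le C\big(\sqrt{Kh}\,\|\chi\|_{L^2}+\eta+a_{l+1}\big)\le C(\eta+a_l).$$
Freezing the time argument of $F$ in (15) costs $Ch$ on a block, by (10). Gronwall's lemma over the rescaled time $\Theta$ then gives
$$\sup_{t\in[t_l,t_{l+1}]}\big|U^r(t)-\Phi^{t_l}_{\sqrt K(t-t_l)}(U^r(t_l))\big|\le Cb_l .$$
Since $u$ is Lipschitz, this and (17) imply, for $l\le k$,
$$\Delta_{l+1}\le\tfrac12\Delta_l+Cb_l,\qquad\sup_{[t_l,t_{l+1}]}\Delta\le C(\Delta_l+b_l).\tag{18}$$
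The first inequality is asserted, and needed, only for full blocks.

Summing the first inequality gives $\sum_{l\le j}\Delta_l\le2\varrho+C\sum_{l<j}b_l$ for $j\le k$. The second then gives
$$a_{j+1}\le C(\eta+\bar z)+Ch\sum_{l\le j}a_l .$$
By the discrete Gronwall lemma,
$$a_{k+1}\le C(\eta+\bar z),\tag{19}$$
with $C$ independent of $k$ and $c_0$. Hence $b_k\le Cc_0$, and $\Delta_{k+1}\le\varrho/2+Cc_0\le\varrho$ if $c_0$ is small. This closes the induction.

### Step 5. Conclusion

On $\mathcal G$ we have $\sup|U^r|\le B$. By (14) and (19), we also have $\delta(T)\le C(\eta+\bar z)$. Therefore
$$\frac1N\sum_i\mathbb P(T_i\le T)\le C\varepsilon .$$
Exchangeability within populations gives (a).

For $t$ in block $k$, (18) gives, on $\mathcal G$,
$$\Delta(t)\le C2^{-k}+C\sum_{l\le k}2^{l-k}b_l .$$
Since $\mathbb E[b_l\mathbf 1_{\mathcal G}]\le C\varepsilon$ and $k\ge\sqrt K\,t/\Theta-1$, part (b) follows. ∎

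## 6. Proof of Theorem 2

Equation (3) was solved in Section 4.

**(a)** The trials are independent given $W$, so
$$\frac1N\sum_{i\in a}\mathbb E[\varphi(\omega_i)\mid W]^m=\mathbb E\Big[\frac1N\sum_{i\in a}\prod_{r=1}^m\varphi(\omega_i^r)\Bigm|W\Big].$$
By Section 5, this is within $C_m\varepsilon$ in $L^1$ of
$$\mu_a^{(m)}\Big[\prod_r\varphi(\omega^r)\Big]=\mathbb E\big[\mathbb E(\varphi(\omega)\mid\zeta_a)^m\big].$$
All the distributions involved are supported in $[-1,1]$, so convergence of the moments proves (a).

**(b)** With four trials, the quantity to be bounded equals
$$\mathbb E\big[(\varphi(\omega_i^1)-\varphi(\omega_i^2))(\varphi(\omega_i^3)-\varphi(\omega_i^4))\,\psi(\omega_j^1)\psi(\omega_j^3)\big].$$
Replacing $\omega_i,\omega_j$ by $\bar\omega_i,\bar\omega_j$ costs $C\varepsilon$. The resulting expectation is zero, because $\bar\omega_i$ is independent of $\bar\omega_j$ and its trials are exchangeable. ∎

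## 7. Proof of Theorem 3

The mechanism is the one proposed in [24]: when a fraction $v$ of the neurons differ, the inputs differ by about $\sqrt v$. To make it rigorous, we use neurons whose row of $W$ has not yet influenced the dynamics.

Primes denote the perturbed copy, and $P_j(t)$ counts the atoms of $\pi_j$ up to time $t$. Take $s_0=\min(T-t_0,\gamma/(6L))$ and fix $s\in(0,s_0]$. Condition on the times of all Poisson atoms, but not on their heights.

A *candidate* is an unforced neuron of population $a$ that has exactly one atom in $[0,t_0+s]$, and whose atom comes after $t_0$. It *succeeds* if that atom is accepted in exactly one copy.

A neuron $j\in a$ is *$b$-marked* at time $t$ if $P_j(t)\le b$ and $|Y_j'(t-)-Y_j(t-)|\ge\gamma/2$. By (A2), the two outputs of a successful candidate differ by at least $\gamma-3Ls\ge\gamma/2$ after its atom. So it stays $1$-marked until time $t_0+s$.

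Choose $C_2$ so that, with probability tending to one,
$$\sup_t|U(t)|\le C_2\quad\text{and}\quad \frac1N\sum_j(1+P_j(T))^2\le C_2.\tag{20}$$
This is possible by Theorem 1(b) and the law of large numbers. Define
$$\mathsf p(d)=\frac{d/N}{\sqrt{d/N+1/K}},\qquad\text{so that}\qquad\frac1{\mathsf p(d)}\le\sqrt{\frac Nd}+\frac N{d\sqrt K}.$$

**Lemma 3.** *Let $N$ be large, and let candidate $i$ have its atom at time $t$. Condition further on the initial data, the heights of earlier atoms, and the rows of all neurons that have an earlier atom. Suppose that $|U(t-)|\le C_2$, that the second bound in (20) holds, and that at least $d\ge1$ neurons are $b$-marked. Then $i$ succeeds with conditional probability at least $c_b\,\mathsf p(d)$.*

*Proof.* Constants may depend on $b$. The conditioning determines both copies before time $t$. Row $i$ and the height of the atom of $i$ are independent of it. So the success probability is
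$$L^{-1}\,\mathbb E\big|f(t,\omega_i,X_i'(t))-f(t,\omega_i,X_i(t))\big|,$$
where the expectation is over row $i$.

Choose a set $\mathcal D$ of $d$ marked neurons. Write $X_i=x_0+Z_0$ and $X_i'-X_i=Z=z_0+Z_1$, where
$$Z_0=\sum_{j\in\mathcal D}V_{ij}Y_j(t-),\qquad Z_1=\sum_{j\in\mathcal D}V_{ij}\big(Y_j'(t-)-Y_j(t-)\big).$$
The pair $(x_0,z_0)$ depends only on the other entries of the row. By Chebyshev's inequality, $|x_0|\le C$ with probability at least $\frac12$. Fix such a pair, and put $v=d/N$ and $w=z_0^2+v$. By (W) and $S_{aa}>0$,
$$\mathbb EZ^2\ge cw,\qquad\mathbb E(Z_0^2+Z_1^2)\le Cv,\qquad\mathbb E(Z_0^4+Z_1^4)\le C(v^2+v/K).$$

Let $\mathcal E=\{Z_0^2+Z_1^2\le B^2\}$. Then
$$\mathbb E[Z^2\mathbf 1_{\mathcal E^c}]\le B^{-2}\,\mathbb E[Z^2(Z_0^2+Z_1^2)]\le CB^{-2}w .$$
For a large constant $B$, we therefore have $\mathbb P(\mathcal E)\ge\frac12$ and $\mathbb E[Z^2\mathbf 1_{\mathcal E}]\ge cw$.

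On $\mathcal E$, the input $X_i$ is bounded. By (N), $f(t,\omega_i,\cdot)$ is monotone, with slope bounded away from zero on bounded sets. It thus suffices to prove
$$\mathbb E[(|Z|\wedge1)\mathbf 1_{\mathcal E}]\ge c\,\mathsf p(d).$$
If $|z_0|\ge B+1$, then $|Z|\ge1$ on $\mathcal E$, and we are done because $\mathsf p(d)\le1$. Otherwise $|Z|\le2B+1$ on $\mathcal E$, so truncating at $1$ costs only a constant factor. Since $\mathbb EZ^4\le C(w^2+w/K)$, Hölder's inequality gives
$$\mathbb E[|Z|\mathbf 1_{\mathcal E}]\ge\frac{\mathbb E[Z^2\mathbf 1_{\mathcal E}]^{3/2}}{(\mathbb EZ^4)^{1/2}}\ge\frac{cw}{\sqrt{w+1/K}}\ge c\,\mathsf p(d).\qquad∎$$

Reveal the candidates in the order of their atoms. Once $|U|$ has exceeded $C_2$, declare all later candidates successful. By (20), this convention changes nothing with probability tending to one. It lets us use the lower bound of Lemma 3 at every step.

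**Ignition.** Fix $\alpha>0$. Choose $b$ large, and then $s'<s/2$ small, so that:

- $L(2b+3)s'\le\gamma/2$;
- with probability at least $1-\alpha$, a given neuron has $P_j(T)\le b$ and no atom in $(t_0,t_0+s']$.

By Markov's inequality, with probability at least $1-2\alpha$, at least half of the forced neurons are $b$-marked throughout $(t_0,t_0+s']$.

With probability tending to one, this window contains the atoms of at least $cs'N$ candidates. Each succeeds with conditional probability at least $c_b\,\mathsf p(\lceil n_0/2\rceil)$. Moreover,
$$\frac{N\,\mathsf p(\lceil n_0/2\rceil)}{n_0}\ge\frac{c}{\sqrt{n_0/N+1/K}}\to\infty .$$
By comparison with a binomial variable, at least $n_0$ candidates succeed in this window, except on an event of probability $2\alpha+o(1)$.

**Growth.** With probability tending to one, the window $(t_0+s/2,t_0+s]$ contains the atoms of at least $c'sN$ candidates, where $c'=Le^{-LT}/4$.

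Put $d_*=\lceil c_*s^2N\rceil$, with $c_*$ small. Consider the number of candidates needed to raise the number of successes from $n_0$ to $d_*$. By Lemma 3 with $b=1$, it is stochastically dominated by a sum of independent geometric variables with parameters $c_1\mathsf p(d)$, for $n_0\le d<d_*$. This sum has mean at most
$$C\sqrt{Nd_*}+\frac{CN(1+\log(N/n_0))}{\sqrt K}=C\sqrt{c_*}\,sN+o(N).$$
Its variance is at most $C(N\log N+N^2/K)=o(N^2)$.

Choose $c_*$ so that $C\sqrt{c_*}\le c'/2$. This choice does not depend on $s$, $b$ or $\alpha$. By Chebyshev's inequality, at least $d_*$ candidates succeed by time $t_0+s$, except on an event of probability $2\alpha+o(1)$. Since $\alpha$ is arbitrary, the theorem follows. ∎
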